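\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\g}{\mathfrak g}\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}\newcommand{\s}{\mathfrak s}
\newcommand{\z}{\mathfrak z}\newcommand{\m}{\mathfrak m}
\newcommand{\h}{\mathfrak h}\newcommand{\ii}{\mathfrak i}
\newcommand{\jj}{\mathfrak j}\newcommand{\n}{\mathfrak n}
\newcommand{\q}{\mathfrak q}\newcommand{\lv}{\mathfrak l}
\newcommand{\aaa}{\mathfrak a}\newcommand{\uu}{\mathfrak u}
\newcommand{\cc}{\mathfrak c}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gr}{\operatorname{gr}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{{\rm ev}}\newcommand{\od}{{\rm od}}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}[1]{\medskip\noindent{\it #1}}
\newcommand{\qed}{\hfill q.e.d.\medskip}

\title{Isoparametric submanifolds and polar foliations\\ with non-flat sections\\
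in symmetric spaces of non-compact type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every isoparametric submanifold of a symmetric space of
non-compact type is the canonical extension of a product whose factors are a
submanifold with flat sections, points, and isoparametric submanifolds of rank
one spaces. Neither homogeneity nor curvature-adaptedness is assumed. The same
structure theorem holds for arbitrary polar foliations, with no condition on
the mean curvature, if the sections have no hyperbolic plane as a factor. This
exception is necessary, as we show by constructing polar foliations of a new
kind on $Sp(n,\C)/Sp(n)$.
\end{abstract}

\section{Introduction}
A submanifold of a symmetric space {\it has sections} if each of its normal
spaces is tangent to a totally geodesic submanifold, called a section. It is
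{\it isoparametric} in the sense of [HLO] if, in addition, its normal bundle is
flat and its nearby parallel submanifolds have constant mean curvature in the
radial directions. A {\it polar foliation} is a singular Riemannian foliation
such that every point lies on a totally geodesic submanifold which meets all
leaves orthogonally and has the dimension complementary to the regular leaves.
It is {\it hyperpolar} if these sections are flat. The regular leaves of a polar
foliation have flat normal bundle and sections.

In symmetric spaces of compact type, non-flat sections are well understood.
Polar foliations are isoparametric there [LR]. Lytchak [L] proved that they
split into hyperpolar factors, trivial factors and factors on rank one spaces,
except possibly for factors whose sections are two-dimensional of positive
curvature. On irreducible spaces of higher rank this exception was removed by
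Kollross and Lytchak [KL] for group actions, and recently by Wiesendorf [Wi]
for foliations.

Much less is known in the non-compact case. Wu [Wu] classified the
isoparametric submanifolds of real hyperbolic spaces, and products of space
forms are treated in [CLY]. In arbitrary rank, Koike [Koi] used a Cartan type
identity to show that a curvature-adapted analytic isoparametric hypersurface
without focal points of non-Euclidean type on the ideal boundary is a principal
orbit of a Hermann action. In higher codimension the sections need not be flat,
since every boundary component occurs as a section [BDT]. As far as we know, the
structure results for non-flat sections in irreducible spaces of higher rank all
concern group actions. Kollross [Kol] treated reductive groups by duality.
D\'iaz-Ramos and Lorenzo-Naveiro [DL1] showed that a polar homogeneous foliation
of codimension two is hyperpolar or comes from rank one, and they point out in
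[DL2] that no restriction on the sections is known in higher codimension.

In this paper we determine how non-flat sections arise, without assuming a
group action. Let $X=G/K$ be a symmetric space of non-compact type and $o=eK$.
A subset $\Psi$ of a system $\Pi$ of simple restricted roots defines a parabolic
subgroup $L_\Psi N_\Psi$. The orbit $F_\Psi=L_\Psi\cdot o$ is totally geodesic;
it is the product of a Euclidean space and a boundary component. The map
$N_\Psi\times F_\Psi\to X$ is a diffeomorphism. For $M'\subset F_\Psi$, the set
$N_\Psi\cdot M'$ is called the {\it canonical extension} of $M'$ ([BT], [DV]).
We allow $\Psi=\Pi$, in which case $N_\Psi=\{e\}$ and $F_\Psi=X$.

\st{Theorem A.} {\sl Let $M\ni o$ be a connected isoparametric submanifold of a
symmetric space $X$ of non-compact type. Then there are $\Pi$, $\Psi$ and a
Riemannian splitting $F_\Psi=X_0\times X_1\times\cdots\times X_r$ such that,
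near $o$,
$$M=N_\Psi\cdot(M_0\times M_1\times\cdots\times M_r),\leqno(1.1)$$
where the submanifolds $M_i\subset X_i$ have the following properties.

{\rm(i)} $M_0$ has flat normal bundle and flat sections (possibly of dimension
zero), and $N_\Psi\cdot(M_0\times X_1\times\cdots\times X_r)$ is isoparametric.

{\rm(ii)} For $i\ge1$, $X_i$ is irreducible of non-compact type. Either $M_i$ is
a point, or $X_i$ has rank one and $M_i$ is isoparametric with real hyperbolic
spaces as sections.

If $M$ is closed in $X$, then $(1.1)$ holds globally. Conversely, $(1.1)$ is
isoparametric whenever {\rm(i)} and {\rm(ii)} hold.}

\st{Remark 1.1.} Theorem A reduces the classification of isoparametric
submanifolds to the case of flat sections and the case of rank one. We do not
treat these two cases here. The theorem applies in particular to principal
orbits of polar actions.

\medskip
In the non-compact case a polar foliation need not be isoparametric.
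Nevertheless, we have the following counterpart of Lytchak's theorem.

\st{Theorem B.} {\sl Let $\mathcal F$ be a polar foliation of a symmetric space
$X$ of non-compact type whose sections have no hyperbolic plane as a de Rham
factor. Then there are a splitting $F_\Psi=X_0\times\cdots\times X_r$ and polar
foliations $\mathcal F_i$ of $X_i$ such that the leaves of $\mathcal F$ are the
canonical extensions of the leaves of
$\mathcal F_0\times\cdots\times\mathcal F_r$. Here $\mathcal F_0$ is
hyperpolar. For $i\ge1$, either the leaves of $\mathcal F_i$ are points, or $X_i$
has rank one and the sections of $\mathcal F_i$ are real hyperbolic spaces.}

\medskip
In contrast with the compact case, the exception in Theorem B does occur.

\st{Theorem C.} {\sl For $n\ge2$, the space $Sp(n,\C)/Sp(n)$ admits a Riemannian
submersion onto a hyperbolic plane whose fibres form a polar foliation, such
that no group $N_\Psi\ne\{e\}$ preserves all the fibres.}

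\st{Remark 1.2.} (i) The space in Theorem C is irreducible of rank $n$. So the
conclusion of Theorem B fails for this foliation, and its leaves are not
isoparametric. We do not classify the exceptional foliations.

(ii) If all restricted roots have multiplicity one, as for $SL(n,\R)/SO(n)$,
then Theorem B holds without exception (see Remark 6.1).

\medskip
A submanifold $M$ has a {\it focal point of non-Euclidean type} on the ideal
boundary if, along some normal geodesic $\gamma$, there is an $M$-Jacobi field
$Y$ with $|Y(t)|/t\to0$ as $t\to\infty$ such that the plane spanned by
$\gamma'(0)$ and $Y(0)$ has non-zero curvature (see [Koi]).

\st{Corollary D.} {\sl Let $M$ be an isoparametric submanifold of positive
dimension in an irreducible symmetric space of non-compact type and rank at least
two. If $M$ is compact, or has no focal point of non-Euclidean type on the ideal
boundary, then its sections are flat.}

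\medskip
The proofs go as follows. Along a non-flat factor of a section, the relevant
$M$-Jacobi fields are Killing fields. They form a subspace $\h$ of a module over
the isometry algebra $\s$ of that factor, and $\h$ is isotropic for an
$\s$-valued two-form. We show that the fields in $\h$ which decay at infinity span
a submodule. This submodule generates the nilradical of a parabolic subalgebra,
which turns out to be constant along $M$. The role of the Cartan type identity is
taken by Lemma 5.2: along the fibres of the Gauss map at infinity, the shape
operators are polynomial and have constant norm, so they are constant. The kernel
of the normal Jacobi operator, which we study in Lemma 4.1, is also central in
[Wi].

Section 2 fixes the notation and states the main step, Proposition 2.1.
Sections 3 to 6 prove it. In Section 7 we deduce Theorems A and B and
Corollary D, and in Section 8 we prove Theorem C.

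\section{Basic notions}
For the sake of an induction, we allow $X$ to have a Euclidean factor. Let $G$ be
the transvection group, $\g=\kk\oplus\p$ the Cartan decomposition at $o$ and
$\theta$ its involution. Fix an invariant symmetric form $B$ on $\g$ with
$B(\kk,\p)=0$ which is negative definite on $\kk$ and equals the metric on
$\p=T_oX$. Put $|Y|^2=-B(Y,\theta Y)$. Unless otherwise stated, ``orthogonal''
and ``isotropic'' refer to $B$. We identify $T_{g\cdot o}X$ with $\Ad(g)\p$. A
vector field $\xi$ along a curve with velocity $U$ is then a curve in $\g$, and
$$\dot\xi=[U,\xi]+\nabla_U\xi.\leqno(2.1)$$

Let $\q$ be a parabolic subalgebra with nilradical $\n=\q^\perp$. Then
$\lv=\q\cap\theta\q$ is a Levi factor. Every maximal abelian subspace of
$\lv\cap\p$ is maximal abelian in $\p$, and $\q$ is standard for a suitable system
of simple roots.

\st{Fact 1} ([BoT, Proposition 3.1]). {\sl If $\uu\subset[\g,\g]$ is a subalgebra
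consisting of nilpotent elements, then some parabolic subalgebra contains the
normalizer of $\uu$ and has $\uu$ in its nilradical.}

\medskip
Let $M$ have flat normal bundle $\nu M$ and sections, and let $A$ be its shape
tensor. We identify the normal spaces by parallel transport, passing to the
universal covering of $M$ if necessary. For $\xi\in\nu_xM$ and $U\in T_xM$, take
the Jacobi field along $\exp(t\xi)$ with initial value $U$ and initial derivative
$-A_\xi U$, and transport its value at $t=1$ back to $x$. This defines an
endomorphism of $T_xM$, whose determinant we denote by $\delta_x(\xi)$. The
end-point map of $\xi$ is singular at $x$ exactly when $\delta_x(\xi)=0$. The
radial mean curvatures of the parallel submanifolds are
$-\frac d{dt}\log\delta_x(t\xi)$. Hence $M$ is isoparametric if and only if
$\delta_x$ is independent of $x$.

Suppose $M=N_\Psi\cdot(M_0\times\cdots\times M_r)$. Then $M$ has flat normal
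bundle and sections if and only if all the $M_i$ do. Its parallel normal fields
are the $N_\Psi$-invariant extensions of those of the product, and its additional
Jacobi fields are the Killing fields in $\n_\Psi$. Therefore
$$\delta^M(\xi)=e^{-\tr(\ad\xi|\n_\Psi)}\prod_i\delta^{M_i}(\xi_i)\qquad
(\xi=\textstyle\sum_i\xi_i).\leqno(2.2)$$
The trace vanishes for $\xi\in[\lv_\Psi,\lv_\Psi]$.

\st{Fact 2} ([A1], [A2]). {\sl Let $\mathcal F$ be a polar foliation of a complete
simply connected manifold. Its leaves are closed and embedded. The end-point maps
of the parallel normal fields of a regular leaf have constant rank, and their
images are the leaves of $\mathcal F$.}

\medskip
The main step splits off one factor of the section.

\st{Proposition 2.1.} {\sl Let $M\ni o$ be connected, with flat normal bundle and
sections. Let $\nu_1$ be a non-flat irreducible factor of the Lie triple system
$\nu_oM$. Assume one of the following conditions.

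{\rm(I)} The function $\delta_x|_{\nu_1}$ is independent of $x$.

{\rm(E)} $M$ is closed, $\dim\nu_1\ge3$, and the zero set of $\delta_x|_{\nu_1}$ is
independent of $x$.

Then there is a splitting $F_\Psi=X_0\times X_1$, with $X_1$ irreducible, such
that $M=N_\Psi\cdot(M_0\times M_1)$ near $o$ and $\nu_oM_1=\nu_1$. Either $M_1$ is
a point, or $X_1$ has rank one and $\nu_1$ has constant curvature. If $M$ is
closed, the equality holds globally.}

\section{Killing fields along a factor of the section}
Let $M$ and $\nu_1$ be as in Proposition 2.1, and write $\nu_oM=\nu_1\oplus\nu'$.
The algebra $\s=[\nu_1,\nu_1]\oplus\nu_1$ is simple. Let $S\subset G$ be the
corresponding connected group and $K_S=S\cap K$. Let $\z$ be the centralizer of
$\s$ and put $\m=(\s+\z)^\perp$. Then
$$\g=\s\oplus\z\oplus\m$$
is a $\theta$-stable decomposition. We have $\nu'\subset\z$ and $[\z,\m]\subset\m$,
and $\m$ is an $\s$-module without trivial summands. Subscripts $\kk,\p,\z$ on a
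vector denote its components.

The curvature tensor is parallel and preserves the normal spaces. So normal
parallel transport preserves the Lie triple product, and it extends to a smooth
family of embeddings $\varphi_x:\s\to\g$. We work on the universal covering of
$M$, but write as if it were embedded. Put
$$\widehat M=\{g\in G\mid g\cdot o\in M,\ \Ad(g)|_\s=\varphi_{g\cdot o}\}.$$
Tangent vectors of $G$ are left translated to $\g$, and tensors at $g\cdot o$ are
moved to $o$ by $g^{-1}$.

\st{Lemma 3.1.} {\sl $\widehat M$ is a principal bundle over $M$ with compact
structure group. We have $T_g\widehat M=\h_g\oplus\z_g$, where $\z_g\subset\z$ and
$\h_g\subset\m$. For $Y,Y'\in\h_g$ and $\xi\in\nu_1$ the following hold.

{\rm(a)} The map $Y\mapsto Y_\p$ is an isomorphism of $\h_g$ onto $\m\cap\p$.

{\rm(b)} $B(Z,[Y,Y'])=0$ for all $Z\in\s$.

{\rm(c)} $A_\xi Y_\p=-[Y_\kk,\xi]$, and $\delta_{g\cdot o}(\xi)$ is the determinant
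of the endomorphism $Y_\p\mapsto(e^{-\ad\xi}Y)_\p$ of $\m\cap\p$.

{\rm(d)} $B(\eta,[Y,Y'])=0$ for every normal vector $\eta$ orthogonal to $\nu_1$.

{\rm(e)} $\Ad(g)\s$ and $\Ad(g)\h_g$ are constant along curves tangent to $\z_g$.}

\pf{Proof.} We compute at $o$; every other point is treated in the same way. Note
that $\m\cap\p\subset T_oM$. Let $U\in T_oM$. By Whitehead's lemma there is a
unique $Y=Y_U\in\s\oplus\m$ with $d\varphi(U)=\ad Y\circ\varphi$. By (2.1),
$$[Y_\p,\xi]=[U,\xi],\qquad[Y_\kk,\xi]=-A_\xi U\qquad(\xi\in\nu_1).$$
The first equation shows that $Y_\p=U-U_\z\in\m$. The second shows that
$Y_\kk\perp[\nu_1,\nu_1]$. Hence $Y\in\m$, and $A_\xi$ takes values in $\m$. As
$A_\xi$ is symmetric, it vanishes on $T_oM\cap\z$, so $Y_U=0$ for $U\in\z$.

Along any curve in $M$, the equation $\dot gg^{-1}=Y_U+U_\z$ defines a lift to
$\widehat M$. Thus $\widehat M$ is a principal bundle whose group is the
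centralizer of $\s$ in $K$, and $\h_e=\{Y_U\}$ satisfies (a).

The Maurer--Cartan form of $\widehat M$ has no $\s$-component. The $\s$-component
of the Maurer--Cartan equation therefore gives (b).

By the second equation above, the Killing field $Y$ restricts to an $M$-Jacobi
field along $\exp(t\xi)$. The $M$-Jacobi fields with initial value in
$T_oM\cap\z$ are parallel. This gives (c).

Extend $\eta$ to a parallel normal field. Along a curve $g(t)$ with velocity $Y$
it has the form $\Ad(g(t))\eta(t)$ with $\eta(t)\in\z$. By (2.1),
$A_\eta Y_\p\equiv-[Y_\kk,\eta]$ modulo $\z$. The symmetry of $A_\eta$ now gives
(d).

Finally, $x\mapsto\varphi_x$ has constant rank, and $\Ad(g)\h_g$ is identified with
the image of its differential. This image is constant along the fibres of the
map, which gives (e).\qed

\section{Admissible subspaces}
This section is linear algebra. We call a subspace $\h\subset\m$ {\it admissible}
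if it satisfies (a) and (b) of Lemma 3.1. Let $\ii$ be the largest submodule of
$\m$ contained in $\h$. Since $\ii=[\s,\ii]$, condition (b) gives
$$B(\ii,\h)=0.\leqno(4.1)$$

We call $v\in\nu_1$ {\it regular} if it lies in a maximal abelian subspace of
$\nu_1$ whose distinct weights on $\g$ take distinct values at $v$. We identify
these weights with their values at $v$. For a subspace $\mathfrak e$ invariant
under $\ad v$, we write $\mathfrak e_\lambda$, $\mathfrak e_{\ge\lambda}$, etc.,
for its weight spaces and their sums. Let $\gr_\lambda$ be the projection of
$\h\cap\m_{\ge\lambda}$ to $\m_\lambda$. Then
$$\gr\h:=\bigoplus_\lambda\gr_\lambda=\lim_{t\to\infty}e^{-t\ad v}\h,$$
so $\gr\h$ also satisfies (b).

We call a regular $v$ {\it generic} for $\h$ if all the numbers
$\dim(\h\cap\m_{\ge\lambda})$ and $\dim(\h\cap\m_{\le\lambda})$ are minimal among
the $K_S$-conjugates of $v$. By the Iwasawa decomposition they are then minimal
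among the $S$-conjugates. The generic elements are open and dense in the
$K_S$-orbit of a regular element, and $-v$ is generic together with $v$. We shall
use three simple observations.

First, a submodule $\jj\subset\m$ is generated by $\jj_{>0}$, and it is spanned by
the spaces $\jj_{>0}$ as $v$ runs through the generic elements. Indeed, $\jj_{>0}$
contains the highest weight vectors, and the span of its $K_S$-conjugates is
$S$-invariant by the Iwasawa decomposition.

Secondly, $\sum_\lambda\lambda\dim\gr_\lambda$ is the lowest eigenvalue of $\ad v$
occurring in the Pl\"ucker vector of $\h$. If this {\it total weight} vanishes for
both $v$ and $-v$, then $[v,\h]\subset\h$. This holds for any subspace of $\m$.

Thirdly, let $v$ be generic, $\alpha>0$ a root of $\s$, $F\in\s_{-\alpha}$ and
$k_t=\exp t(F+\theta F)$. Every $Y\in\h\cap\m_{\ge\lambda}$ extends to a smooth
curve $Y(t)\in\Ad(k_t)^{-1}\h\cap\m_{\ge\lambda}$. Differentiating
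$\Ad(k_t)Y(t)\in\h$, we get
$$[F+\theta F,Y]+\dot Y\in\h,\qquad\dot Y\in\m_{\ge\lambda}.\leqno(4.2)$$
In particular $[F,\gr_\lambda]\subset\gr_{\lambda-\alpha}$.

\st{Lemma 4.1.} {\sl Let $\h$ be admissible and $v$ generic.

{\rm(i)} $\gr_0=\h\cap\m_0=\ii_0$, and this space projects isomorphically onto
$\m_0\cap\p$.

{\rm(ii)} For $\lambda\ne0$, $\gr_{-\lambda}$ is the annihilator of $\gr_\lambda$ in
$\m_{-\lambda}$. The space $\gr\h$ is admissible, and
$[\s_\alpha,\gr_\lambda]\subset\gr_{\lambda+\alpha}$ for every root $\alpha$ with
$\lambda+\alpha\ne0$.

{\rm(iii)} $\h^\perp\cap\m_{>0}=[v,\h\cap\m_{>0}]$.}

\pf{Proof.} The image of $\h$ in $\m/\m_0$ is isotropic for the symplectic form
$B([v,\cdot],\cdot)$, and $\dim\h=\dim\m_{>0}+\dim(\m_0\cap\p)$. Hence
$\dim(\h\cap\m_0)\ge\dim(\m_0\cap\p)$.

Let $y\in\gr_0\cap\kk$ and $F\in\s_{-\alpha}$ with $\alpha>0$. Then $[F,y]\in\gr\h$,
so (b) gives
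$$0=B([\theta F,y],[F,y])=-|[F,y]|^2.$$
Thus $y$ commutes with all $F$ and $\theta F$, hence with $\s$, and so $y=0$. It
follows that $\gr_0=\h\cap\m_0$ and that this space projects isomorphically onto
$\m_0\cap\p$.

For $a\in S$ near $e$, the space $\Ad(a)^{-1}\h$ is admissible and $v$ is generic
for it. Its $\gr_0$ does not change when $a$ is multiplied on the right by
$\exp\s_{>0}$. Hence neither does $\Ad(a)^{-1}\h\cap\m_0$. Using $-v$, we get the
same for $\exp\s_{<0}$. Since $\s_{>0}$ and $\s_{<0}$ generate $\s$, the space
$\Ad(a)^{-1}\h\cap\m_0$ is independent of $a$. So $\Ad(a)(\h\cap\m_0)\subset\h$ for
all $a$ near $e$, and $\h\cap\m_0\subset\ii$. This proves (i).

By (b) with $Z=v$, we have $\gr_\lambda\perp\gr_{-\lambda}$ for $\lambda\ne0$. By (i),
$\sum_{\lambda\ne0}\dim\gr_\lambda=\dim\m_{>0}$. So these spaces annihilate each
other exactly. In particular $\gr_{-\lambda}\cap\theta\gr_\lambda=0$, and $\gr\h$
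satisfies (a). By (b), $[\s_\alpha,\gr_\lambda]\perp\gr_{-\lambda-\alpha}$. This
proves (ii).

In (iii), the inclusion $\supset$ follows from (b), and the dimensions agree by
(ii).\qed

\st{Lemma 4.2.} {\sl If $\s$ has real rank at least two, then $\h=\ii$ and
$\m=\ii\oplus\theta\ii$.}

\pf{Proof.} Let $v$ be generic and $d(\lambda)=\dim\gr_\lambda$. Denote by $r_\alpha$
the reflection in a root $\alpha$. If $\lambda\notin\R\alpha$, then
$\bigoplus_j\gr_{\lambda+j\alpha}$ is an $\mathfrak{sl}_2$-module by Lemma 4.1(ii),
so $d(\lambda)=d(r_\alpha\lambda)$.

If $0\ne\lambda\in\R\alpha$, choose a root $\beta$ which is neither proportional nor
orthogonal to $\alpha$, and put $\gamma=r_\alpha\beta$. Applying the previous case
three times, we get
$$d(\lambda)=d(r_\beta\lambda)=d(r_\alpha r_\beta\lambda)=d(r_\gamma(-\lambda))=d(-\lambda).$$
Thus $d$ is invariant under the Weyl group, and the total weight is zero. The
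same holds for $-v$. So $\h$ is invariant under all generic $v$, and these span
$\nu_1$. Hence $\h=\ii$. The submodule $\m\cap(\ii+\theta\ii)^\perp$ lies in $\kk$ by
(a). It therefore commutes with $\nu_1$ and is zero.\qed

In the situation of Lemma 4.2 we put $\m'=0$. Now let $\s$ have real rank one.
Let $\alpha$ be its indivisible positive root, and normalize $v$ by $\alpha(v)=2$.
Every non-zero $F\in\s_{-\alpha}$ spans an $\mathfrak{sl}_2$ together with
$\theta F$ and $v$, so all weights are integers. Write $\g=\g^\ev\oplus\g^\od$ for
the decomposition into even and odd weights, and similarly for submodules. Every
submodule of $\m^\ev$ is generated by its zero weight space. Put
$$\m'=\m^\ev\cap(\ii^\ev+\theta\ii^\ev)^\perp,\qquad\text{so that}\quad
\m^\ev=\ii^\ev\oplus\theta\ii^\ev\oplus\m'.$$

\st{Lemma 4.3.} {\sl Let $\s$ have real rank one and let $v$ be generic.

{\rm(i)} $\m'_0\subset\kk$, and $\ii^\ev$ is a maximal isotropic submodule of
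$\m^\ev$.

{\rm(ii)} $\gr_\lambda=\ii_\lambda$ for even $\lambda\ge0$, and
$\dim\gr_\lambda=\frac12\dim\m_\lambda$ for odd $\lambda$.

{\rm(iii)} If $\m'\ne0$, then $\nu_1$ has constant curvature.}

\pf{Proof.} By Lemma 4.1(i), $\ii_0+\theta\ii_0$ contains $\m_0\cap\p$. So $\m'_0$ lies
in $\kk$ and is definite. Hence $\m'$ has no non-zero isotropic submodule, which
gives (i).

For even $\lambda\ge0$, the map $(\ad F)^{\lambda/2}$ is injective on
$\m_\lambda/\ii_\lambda$ and sends $\gr_\lambda$ into $\gr_0=\ii_0$. The odd part of
$\gr\h$ is an $\mathfrak{sl}_2$-module by Lemma 4.1(ii), so
$\dim\gr_\lambda=\dim\gr_{-\lambda}$ for odd $\lambda$. This gives (ii).

Suppose that $2\alpha$ is a root of $\s$, and let $0\ne E\in\s_{2\alpha}$. By (ii) and
Lemma 4.1(ii), $\m'_{-2}\subset\gr_{-2}$. Then (b) gives $[E,\m'_{-2}]=0$. But $\ad E$
is injective on $\m_{-2}$. So $\m'_{-2}=0$, and hence $\m'=0$.\qed

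We apply this to the family $\h_g$. In rank one, $\ii^\ev_g$ is generated by
$\h_g\cap\m_0$, which is a vector bundle by the dimension count in Lemma 4.1(i).
So the multiplicity of each irreducible module in $\ii_g^\ev$ is lower
semicontinuous in $g$. Each of these modules has a non-zero weight space of
weight zero, and $\dim(\ii_g)_0$ is constant. Therefore all the multiplicities
are constant. By Lemmas 4.1 to 4.3, the generic values of $\dim\gr_\lambda$ are
independent of $g$, in every rank. Consequently, {\it if $v$ is generic for $\h_g$,
then it is generic for all nearby $\h_{g'}$, and the spaces
$\h_{g'}\cap\m_{\ge\lambda}$ form vector bundles near $g$.}

\section{The Gauss map at infinity}
Fix $g_0\in\widehat M$ and a generic $v$ for $\h_{g_0}$. Let $Q_v$ be the parabolic
subgroup with Lie algebra $\g_{\ge0}$. The map
$$\Gamma:\widehat M\to G/Q_v,\qquad\Gamma(g)=gQ_v,$$
records the end point of the normal geodesic in the direction $\Ad(g)v$. Near
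$g_0$ it has constant rank, with kernel $\z_g\oplus(\h_g\cap\m_{\ge0})$. So its
image is locally a submanifold. By Lemma 4.1(iii), the conormal space of this
submanifold at $\Gamma(g)$ is $\Ad(g)W_g$, where
$$W_g=\g_{>0}\cap\h_g^\perp=\s_{>0}\oplus[v,\h_g\cap\m_{>0}].$$
Thus $\Ad(g)W_g$ is constant along the fibres of $\Gamma$. In other words, if $w$ is
a section of the bundle $W$ and $\partial_Y$ denotes the derivative in the direction
$Y$, then
$$\partial_Yw+[Y,w]\in W_g\qquad(Y\in\h_g\cap\m_{>0}).\leqno(5.1)$$

\st{Lemma 5.1.} {\sl Let $\cc=\g$, or let $\s$ have real rank one and $\cc=\g^\ev$. Put
$\jj_g=\ii_g\cap\cc$. Assume that $\dim\jj_g$ is constant and that
$\h_g\cap\cc\cap\m_{>0}=(\jj_g)_{>0}$ for all $g$ and all generic $v$. Then the
following hold.

{\rm(i)} For $Y\in\jj_g$ and small $t$, we have $g\exp tY\in\widehat M$ and
$\jj_{g\exp tY}=\jj_g$.

{\rm(ii)} For each $g$ there is a parabolic subalgebra $\q=\lv\oplus\n$, with
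$\lv=\theta\lv$, such that $\s\subset\lv$ and $\jj_g\subset\n$.

{\rm(iii)} If $\s$ has real rank one, then $\lv\cap\m^\ev=\m'$. Moreover $\lv\cap\p$ has
a maximal abelian subspace $\R v\oplus\aaa'$ with $[\aaa',\s+\m']=0$.}

\pf{Proof.} The space $\jj_g$ is the kernel of a smooth family of linear maps, so it
is smooth in $g$. Its derivative in a direction $Y$ is an $\s$-equivariant map
$\psi_Y:\jj_g\to\m/\jj_g$.

Let $Y\in(\jj_g)_{>0}$, and let $w$ be a section of $\jj_\lambda$ with $\lambda>0$. By
(5.1),
$$\partial_Yw+[Y,w]\in W_g\cap\cc=\s_{>0}\oplus(\jj_g)_{>0}.$$
The first term has weight $\lambda$ and the second has only higher weights. Hence
$\psi_Yw=0$. By the first observation of Section 4, $\psi_Y=0$ for all $Y\in\jj_g$.
Now extend $Y\in\jj_g$ to a vector field by projecting it to the nearby spaces
$\jj_{g'}$. Along the integral curve through $g$ the space $\jj$ is constant, so the
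curve is $g\exp tY$. This proves (i).

Taking commutators of these flows, we see that the subalgebra $\uu$ generated by
$\jj=\jj_g$ is tangent to $\widehat M$, that is, $\uu\subset\z\oplus\h_g$. As $\uu$ is a
submodule of $\cc$, we get $\uu\subset\z\oplus\jj$. By (4.1), $\jj$ lies in the kernel of
$B|_\uu$. This kernel is an ideal, so $\uu$ is isotropic. A non-zero semisimple
subalgebra of $\g$ contains a non-zero element conjugate into $\kk$, and hence is not
isotropic. Therefore $\uu$ is solvable. Since $\jj=[\s,\jj]$, the algebra $\uu$ lies in
the bracket of $\s+\uu$ with its radical. So it consists of nilpotent elements, and
Fact 1 gives $\q$. We have $\s\subset\q\cap\theta\q$ because $\theta\s=\s$. This proves
(ii).

In rank one, Lemma 4.3(i) gives $\n\cap\m^\ev=\ii^\ev$, and hence $\lv\cap\m^\ev=\m'$.
Since $\m'_0\subset\kk$, the centralizer of $v$ in $\lv\cap\p$ is
$\R v\oplus(\lv\cap\z\cap\p)$. Let $\aaa'$ be maximal abelian in the second summand.
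Then $[\aaa',\m'_0]\subset\m'_0\cap\p=0$, and $\m'_0$ generates $\m'$. This proves
(iii).\qed

The next lemma is the only place where condition (I) is used directly.

\st{Lemma 5.2.} {\sl Assume {\rm(I)}. If $v$ is generic for $\h_{g_0}$ and
$Y\in\h_{g_0}\cap\m_{>0}$, then the derivative of $g\mapsto\h_g$ at $g_0$ in the
direction $Y$ vanishes. In particular $[Y,W_{g_0}]\subset W_{g_0}$.}

\pf{Proof.} Let $\tau:\g_{>0}\to\m_{>0}$ be the projection followed by $(\ad v)^{-1}$.
Choose a local section $\zeta$ of the conormal bundle of the image of $\Gamma$ with
$\zeta(\Gamma(g_0))=\Ad(g_0)[v,Y]$. Put $w_g=\Ad(g)^{-1}\zeta(\Gamma(g))\in W_g$. Then
$\tau w_g\in\h_g\cap\m_{>0}$ defines a vector field on $\widehat M$. It is tangent to the
fibres of $\Gamma$ and equals $Y$ at $g_0$.

The flow of this field is $\Phi_t(g)=g\,n(t,w_g)$, where $n(t,w)\in\exp\g_{>0}$ solves
$$n^{-1}\dot n=\tau(\Ad(n)^{-1}w),\qquad n(0,w)=e.$$
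In exponential coordinates, the derivative of the component of weight $\lambda$
involves only components of $n$ of lower weight. So $\log n(t,w)$ is a polynomial in
$(t,w)$. Moreover, for $\lambda\ge0$, the class of $n(t,w)$ modulo $\exp\g_{>\lambda}$
depends only on $w$ modulo $\g_{>\lambda}$.

The differential of $\Phi_t$ at $g_0$ is
$$D_tY'=\Ad(n)^{-1}Y'+n^{-1}d_wn\,(\partial_{Y'}w),$$
which is polynomial in $t$. We claim that
$$D_tY'\equiv Y'\mod\g_{>\lambda}\qquad(Y'\in\h_{g_0}\cap\m_{\ge\lambda}).$$
For $\lambda\le0$ this is clear. For $\lambda>0$, the vector $Y'$ is tangent to the fibre
of $\Gamma$, so $\partial_{Y'}w=-[Y',w]\in\g_{>\lambda}$, and the claim follows.

Take a basis of $\h_{g_0}$ adapted to the filtration, and apply $D_t$ followed by the
projection to $\m$. For small $t$ we obtain a basis $Y_1(t),\dots,Y_d(t)$ of
$\h_t:=\h_{\Phi_t(g_0)}$. It is polynomial in $t$, and its terms of lowest weight form a
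basis of $\gr\h_{g_0}$ which is independent of $t$. Let $f(t)=\det(Y_j(t)_\p)$ and let
$\chi$ be the total weight. By Lemma 3.1(c) and (I),
$$f(t)\,e^{r\chi}\delta(rv)=e^{r\chi}\det\big((e^{-r\ad v}Y_j(t))_\p\big).$$
As $r\to\infty$, the right side tends to a limit which is independent of $t$. This
limit is non-zero because $\gr\h_{g_0}$ is admissible. Hence $f$ is constant.

By Cramer's rule, $\h_t$ is the graph of a map $\m\cap\p\to\m\cap\kk$ which is polynomial
in $t$. So the shape operators $A_\xi(t)$, for $\xi\in\nu_1$, are polynomial in $t$ on
$\m\cap\p$. On the other hand,
$$\frac{d^2}{dr^2}\Big|_{r=0}\log\delta(r\xi)=\tr\big((\ad\xi)^2|_{\m\cap\p}\big)-\tr A_\xi(t)^2,$$
so $\tr A_\xi(t)^2$ is constant by (I). A polynomial with values in symmetric matrices
and with constant norm is constant. By Lemma 3.1(c), these shape operators determine
$\h_t$. Thus $\h_t$ is constant. The last assertion follows from (5.1).\qed

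\section{Proof of Proposition 2.1}
We first show that all decaying Jacobi fields belong to $\ii$.

\st{Lemma 6.1.} {\sl Assume {\rm(I)} or {\rm(E)}. Then $\dim\ii_g$ is constant,
$\m=\ii\oplus\theta\ii\oplus\m'$, and $\h\cap\m_{\ge0}=\ii_{\ge0}$ for generic $v$.}

\pf{Proof.} By Lemmas 4.2 and 4.3, we may assume that $\s$ has real rank one and that
$\m^\od\ne0$. It suffices to prove that $\h^\od:=\h\cap\m^\od$ is a submodule of dimension
$\frac12\dim\m^\od$. For this it is enough to show that, for generic $v$,
$$\dim(\h^\od\cap\m_{>0})=\tfrac12\dim\m^\od_{>0}.\leqno(6.1)$$
Indeed, (6.1) for $v$ and $-v$ gives $\dim\h^\od\ge\frac12\dim\m^\od$. So $\gr(\h^\od)$ is
the whole odd part of $\gr\h$, whose total weight is zero by Lemma 4.3(ii). The same
holds for $-v$. Hence $\h^\od$ is invariant under every generic $v$.

By Lemma 4.3(ii), Lemma 5.1 applies with $\cc=\g^\ev$. Consider the restricted roots of
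$\g$ with respect to $\R v\oplus\aaa'$. The root $\alpha$, extended by zero on $\aaa'$, is
one of them, and $v$ is its coroot. If $2\alpha$ were a root of $\g$, all weights would be
even. So $2\alpha$ is not a root, and all weights lie in $\{0,\pm1,\pm2,\pm3\}$. The spaces
$\s_{-2}$ and $\m'_{-2}$ lie in the restricted root space $\g_{-\alpha}$. Fix
$0\ne F\in\s_{-2}$.

Suppose first that the weight $3$ occurs. Then $\alpha$ is a short root in a component of
type $G_2$, and $\ad F$ maps $\m_3$ isomorphically onto $\m_1$. For $Y\in\h\cap\m_3$, formula
(4.2) gives an element $[F,Y]+\dot Y$ of $\h^\od$, with $\dot Y\in\m_3$. Since
$\dim(\h\cap\m_3)=\frac12\dim\m_3$, we obtain (6.1).

Suppose now that the weight $3$ does not occur. Put $L=\gr_1$. By (4.1), every $u\in L$ is
the leading term of an element
$$Y=u+Y_2\in\h,\qquad Y_2\in\m'_2.$$
We have to show that $Y_2=0$. This is trivial if $\m'=0$, so assume $\m'\ne0$.

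For $0\ne y\in\g_{-\alpha}$, define $\omega_y(u,u')=B(y,[u,u'])$ on $\m_1=\g_1$. This form is
symplectic, because $y$, $\theta y$ and $v$ span an $\mathfrak{sl}_2$. Let $L(t)$ be the space
$\gr_1$ of $\Ad(k_t)^{-1}\h$, with $k_t$ as in (4.2). It is Lagrangian for $\omega_F$. We claim
that it is also Lagrangian for $\omega_y$, for some fixed $y\in\g_{-\alpha}\setminus\R F$.

If $\dim\nu_1\ge3$, take $y\in\s_{-2}\setminus\R F$ and use (b). Otherwise (I) holds, and we
take $0\ne y\in\m'_{-2}$. Let $Y,Y'\in\h\cap\m_{>0}$ have components $u,u'$ of weight one. By
Lemma 5.2, $[Y,[v,Y']]\in W$. Its component of weight two shows that
$$[u,u']\in\s_2\oplus\gr_2=\s_2\oplus\ii_2\subset y^\perp.$$
The same argument applies to the generic elements $\Ad(k_t)v$. As $\s$ and $\ii$ are
$K_S$-invariant, the claim follows.

Extend the vectors $u\in L$ to curves $u(t)\in L(t)$. Since $L(t)$ is Lagrangian for both
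forms,
$$\sigma(u,u')=\omega_F(u,\dot u')\quad\text{and}\quad\sigma'(u,u')=\omega_y(u,\dot u')$$
are well-defined symmetric forms on $L$. Apply (b), with $Z=F$, to $Y$ and the element
(4.2). Only the weights $-1$ and $0$ of $[F,Y]$ contribute, and we obtain
$$\sigma(u,u)=-B([F,Y_2],[F,Y_2])=|[F,Y_2]|^2\ge0,\leqno(6.2)$$
because $[F,Y_2]\in\m'_0\subset\kk$.

Define $T$ by $\omega_y(\cdot,\cdot)=\omega_F(T\cdot,\cdot)$. It preserves $L$, and
$\sigma(Tu,u')=\sigma'(u,u')$. So $T$ induces a self-adjoint operator on the Euclidean space
$L/\ker\sigma$. But $T$ has no real eigenvalue, since $\omega_{y-cF}$ is non-degenerate for all
$c\in\R$. Hence $\sigma=0$. By (6.2), $[F,Y_2]=0$, and so $Y_2=0$.\qed

We can now apply Lemma 5.1 with $\cc=\g$. Fix $g$, and let $\q=\lv\oplus\n$ be the resulting
parabolic subalgebra. By Lemmas 6.1 and 4.3(i), $\ii$ is a maximal isotropic submodule of
$\m$. Hence
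$$\n=\ii\oplus(\n\cap\z),\qquad\lv=\s\oplus\m'\oplus(\lv\cap\z),\qquad
\h\subset\ii^\perp\cap\m=\ii\oplus\m'\subset\q.\leqno(6.3)$$
The subalgebra $\lv_1$ generated by $\s+\m'$ is the ideal of $\lv$ generated by $\s$. If
$\m'=0$, then $\lv_1=\s$. Otherwise $\lv_1$ commutes with the space $\aaa'$ of Lemma 5.1(iii),
so it is simple of real rank one. In both cases $\lv_1$ and $\s$ have the same real rank.

Choose a maximal abelian subspace of $\lv\cap\p$ containing one of $\nu_1$, and simple roots
$\Pi$ for which $\q$ is standard. Let $\Pi_1\subset\Pi$ be the simple roots of $\lv_1$, and put
$$\Psi=\Pi_1\cup\{\beta\in\Pi\mid\beta\perp\Pi_1\}.$$
Then $\q\subset\q_\Psi$, and $\lv_1$ is an ideal of $\lv_\Psi$.

\st{Lemma 6.2.} {\sl We have $\n_\Psi=\ii+[\ii^\perp\cap\m,\ii]_\z$. In particular, $\n_\Psi$
depends only on $\ii$.}

\pf{Proof.} By (6.3), the right side is the ideal of $\q$ generated by $\ii$. The space
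$\n\cap\lv_\Psi$ commutes with $\lv_1$, so $\ii=[\s,\n]\subset\n_\Psi$. Hence this ideal lies in
$\n_\Psi$. Conversely, a root $\beta\in\Pi\setminus\Psi$ does not vanish on the maximal abelian
subspace of $\nu_1$, so $\g_\beta\subset[\s,\n]=\ii$. These root spaces generate $\n_\Psi$ as an
ideal of the minimal parabolic subalgebra.\qed

\st{Lemma 6.3.} {\sl The space $\ii_g$ is constant along every curve tangent to $\h_g$.}

\pf{Proof.} We have $\h=\ii\oplus\h'$ with $\h'=\h\cap\m'$. By Lemma 5.1(i), it remains to show
that the derivative $\psi_{Y'}:\ii\to\m/\ii$ vanishes for $Y'\in\h'$. Let $v$ be generic and
$Y\in\ii_\lambda$ with $\lambda>0$. It suffices to show that $\psi_{Y'}Y=0$.

Take a curve $g(r)$ in $\widehat M$ with $g(0)=g$ and velocity $Y'$. Extend $Y$ to
$Y(r)\in(\ii_{g(r)})_\lambda$, with derivative $\dot Y\in\m_\lambda$ at $r=0$. By Lemma 5.1(i),
$g(r)\exp tY(r)$ lies in $\widehat M$. Under (E) this holds for all $t\in\R$, since $M$ is
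complete and the fibres of $\widehat M$ are compact. Put $\h_t=\h_{g\exp tY}$. Differentiation
in $r$ gives
$$e^{-t\ad Y}Y'+\int_0^te^{-s\ad Y}\dot Y\,ds\ \in\ \z\oplus\h_t\ \subset\ \ii^\perp.$$
The derivative at $t=0$ shows that $\dot Y\in\ii^\perp\cap\m\subset\q$, because $[Y,Y']\in\n$.
Let $DY'\in\m'_\lambda$ be the $\m'$-component of $\dot Y$. It represents $\psi_{Y'}Y$ and is
linear in $Y'$. Since $[Y,\q]\subset\n\subset\z\oplus\ii$, the displayed vector equals $Y'+tDY'$
modulo $\z\oplus\ii$. Also $\h'\cap\m'_{\ge0}=0$ by Lemma 6.1. Therefore
$$\h_t=\ii\oplus(1+tD)\h'.$$

Under (I), Lemma 5.2 gives $D\h'\subset\h'\cap\m'_{>0}=0$, as required.

Assume (E), and suppose that $D\ne0$. Modulo $\m'_0\subset\kk$, the space $(1+tD)\h'$ is the graph
of a map $C_0+tC_1:\m'_{<0}\to\m'_{>0}$ with $C_1\ne0$. We identify such a map $C$ with the
bilinear form $B([v,\cdot],C\cdot)$ on $\m'_{<0}$. Then $C_0$ and $C_1$ are symmetric by (b), and
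$\theta$ is positive definite. Put $C^r=e^{-r\ad v}Ce^{r\ad v}$, which tends to zero as
$r\to\infty$. Choose $r$ so large that $\theta-C_0^r$ is positive definite, and such that
$\delta_{g\cdot o}(rv)\ne0$. The latter is possible since $\delta_{g\cdot o}$ is analytic and
equals $1$ at the origin.

As $C_1^r$ is symmetric and non-zero, $\theta-C_0^r-tC_1^r$ is singular for some real $t$. For
this $t$, the space $e^{-r\ad v}\h_t$ meets $\kk$ non-trivially. By Lemma 3.1(c), $\delta(rv)$
vanishes at the point $g\exp(tY)\cdot o$. This contradicts (E).\qed

\pf{Proof of Proposition 2.1.} Let $\n_g$ denote the algebra $\n_\Psi$ of Lemma 6.2 at $g$. Along
a curve tangent to $\h$, the space $\n_g$ is constant by Lemma 6.3, and it is normalized by the
velocity by (6.3). So $\Ad(g)\n_g$ is constant along such a curve. By Lemma 3.1(e), it is also
constant along curves tangent to $\z_g$. Hence $\Ad(g)\n_g$ is one fixed nilradical $\n_\Psi$ over
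the whole of $M$.

Next we show that the Killing fields in $\n_\Psi$ are tangent to $M$. We must show that $\n_g$ is
orthogonal to the normal space, and this is clear for $\nu_1$. Let $\eta$ be a normal vector
orthogonal to $\nu_1$. Then $\eta\in\z$, so $\eta\perp\ii$. By Lemma 3.1(d), the submodule
$[\eta,\ii]$ is orthogonal to $\h$. By Lemmas 4.1(iii) and 6.1, its positive part lies in $\ii$, so
$[\eta,\ii]\subset\ii$. Hence $\eta\perp[\ii^\perp\cap\m,\ii]$, and $\eta\perp\n_g$ by Lemma 6.2.

It follows that $M=N_\Psi\cdot M'$ near $o$, where $M'=M\cap F_\Psi$, and that the normal spaces of
$M$ along $M'$ are tangent to $F_\Psi$. If $M$ is closed, it is $N_\Psi$-invariant and the equality
is global.

For $x\in M'$, the algebra $\varphi_x(\s)$ lies in the Levi factor of $\q_\Psi$ which is stable
under the Cartan involution at $x$, namely in $\lv_\Psi$. There it generates a simple ideal, which
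equals $\lv_1$ by continuity. Write $F_\Psi=X_0\times X_1$, where $X_1$ is the factor belonging to
$\lv_1$. Then $\nu_1$ is tangent to $X_1$ along $M'$. Either $\lv_1=\s$, or $\lv_1$ has real rank
one. In both cases no non-zero tangent vector of $X_1$ commutes with $\nu_1$. Hence $\nu'$ is
tangent to $X_0$.

So the tangent spaces of $M'$ split along $X_0\times X_1$. By de Rham's theorem, $M'$ is a product
$M_0\times M_1$ locally, and globally if $M$ is closed. If $\m'=0$, then $M_1$ is a point.
Otherwise $X_1$ has rank one, and $\nu_1$ has constant curvature by Lemma 4.3(iii).\qed

\st{Remark 6.1.} Conditions (I) and (E) were used only when $\m'\ne0$. By Lemma 4.3(iii), they are
not needed if $\nu_1$ has non-constant curvature. Nor are they needed if all restricted roots of
$X$ have multiplicity one. In that case Lemma 5.1(iii) gives $\m'_2\subset\g_\alpha=\s_\alpha$, so
$\m'=0$.

\section{Proofs of Theorems A and B}
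\pf{Proof of Theorem A.} Condition (I) holds for every non-flat factor of the section. If there is
no such factor, take $\Psi=\Pi$ and $r=0$. Otherwise Proposition 2.1 gives
$M=N_\Psi\cdot(M_0\times M_1)$. By (2.2), the submanifold $M_0\subset X_0$ satisfies (I) for each
of the remaining non-flat factors. So we can apply Proposition 2.1 to $M_0$, and continue in this
way.

If $N'$ is the unipotent radical of a parabolic subgroup of the transvection group of $X_0$, then
$N_\Psi N'$ is the unipotent radical of a parabolic subgroup of $G$. Hence a canonical extension of
a canonical extension is again a canonical extension. After finitely many steps we arrive at
(1.1), where $M_0$ has flat sections.

By (2.2), the function $\delta^M$ is independent of the point if and only if each of the functions
$e^{-\tr(\ad\xi_0|\n_\Psi)}\delta^{M_0}(\xi_0)$ and $\delta^{M_i}(\xi_i)$, $i\ge1$, is. This gives
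(i), (ii) and the converse.\qed

\pf{Proof of Theorem B.} Let $M$ be a regular leaf, and choose $o\in M$. By Fact 2, condition (E)
holds for every non-flat factor of the section. By (2.2), it is inherited by $M_0$ at each step of
the above induction. So (1.1) holds globally.

By Fact 2, the leaves of $\mathcal F$ are the images of the end-point maps of $M$. Hence they are
the sets $N_\Psi\cdot(L_0\times\cdots\times L_r)$, where each $L_i$ is the image of an arbitrary
end-point map of $M_i$. For fixed $i$, the sets $L_i$ are the intersections of the leaves with a
slice $X_i$, so they form a partition $\mathcal F_i$ of $X_i$. Restricting the vector fields tangent
to $\mathcal F$ to the slice and projecting them to $TX_i$, we see that $\mathcal F_i$ is a singular
foliation. A geodesic of the slice is orthogonal to $\mathcal F_i$ exactly when it is orthogonal to
$\mathcal F$. So $\mathcal F_i$ is a polar foliation, and its sections are those of $M_i$.\qed

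\pf{Proof of Corollary D.} Suppose that the sections are not flat, and apply Proposition 2.1. If
$\Psi=\Pi$, then $X_1=X$, so $M$ is a point or $X$ has rank one. Hence $\n_\Psi\ne0$. A compact $M$
would contain an $N_\Psi$-orbit, which is impossible. Moreover $\ii\ne0$ by Lemma 6.2. Take
$0\ne Y\in\ii_\lambda$ with $\lambda>0$. Along $\exp(tv)$ this is an $M$-Jacobi field of length
$e^{-\lambda t}|Y_\p|$, and the plane spanned by $v$ and $Y_\p$ has negative curvature. So $M$ has a
focal point of non-Euclidean type.\qed

\section{Proof of Theorem C}
Let $\Omega$ be the standard complex symplectic form on $V=\C^{2n}$, and put
$\omega={\rm Re}\,\Omega$. In this section $\perp$ refers to $\omega$. The space $X=Sp(n,\C)/Sp(n)$
consists of the conjugate-linear maps $J$ of $V$ such that
$$J^2=-1,\qquad\Omega(Jx,Jy)=\overline{\Omega(x,y)},\qquad\Omega(x,Jx)>0\quad(x\ne0).$$
Each $J$ defines an inner product $g_J=\omega(\cdot,J\cdot)$. The tangent space $T_JX$ consists of
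the $g_J$-symmetric elements of $\mathfrak{sp}(n,\C)$, with the real trace form as its metric.

Fix a real subspace $\Lambda\subset V$ of dimension $2n-1$ with
$$\omega(\Lambda,\Lambda)=0,\qquad\Lambda\cap i\Lambda=0.$$
For example, take a hyperplane of $e^{i\pi/4}\R^{2n}$. Then $\Lambda^\perp/\Lambda$ is a symplectic
plane. The $g_J$-orthogonal complement of $\Lambda$ in $\Lambda^\perp$ is the $J$-invariant plane
$$P_J=\Lambda^\perp\cap J\Lambda^\perp.$$
So the quotient of $g_J$ is an inner product $\pi(J)$ on $\Lambda^\perp/\Lambda$ with area form
$\omega$. These inner products form a hyperbolic plane $H^2$, and we have defined a map
$\pi:X\to H^2$.

\pf{The fibres of $\pi$ form a polar foliation.} Put $P=P_J$. The form $\Omega$ is real on $P$, so
$P\oplus iP$ is a non-degenerate $J$-invariant complex plane. Let $SL(P)\cong SL(2,\R)$ act
complex-linearly on this plane and trivially on its $\Omega$-orthogonal complement. This subgroup of
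$Sp(n,\C)$ is stable under the Cartan involution at $J$. So $\Sigma_J=SL(P)\cdot J$ is a totally
geodesic hyperbolic plane. Every $J'\in\Sigma_J$ preserves $P$, so $P_{J'}=P$. Hence $\pi$ maps
$\Sigma_J$ isometrically onto $H^2$, for a normalization of $H^2$ which does not depend on $J$.

Let $A\in\mathfrak{sp}(n,\C)$. Along the curve $e^{tA}Je^{-tA}$, the squared quotient norm of the
class of $e\in P$ has derivative $-2g_J(Ae,e)$ at $t=0$. Hence
$$A\text{ is tangent to the fibre at }J\iff g_J(Ae,e)=0\text{ for all }e\in P_J.\leqno(8.1)$$
Suppose that $A$ is symmetric and satisfies (8.1). Let $e_1,e_2$ be an orthonormal basis of $P$. For
$Z\in\mathfrak{sl}(P)$ we get
$$\tr_\R(AZ)=2\sum_jg_J(AZe_j,e_j)=0.$$
So the fibres are orthogonal to $\Sigma_J$. Therefore $\pi$ is a Riemannian submersion whose
horizontal spaces are tangent to the planes $\Sigma_J$. Its fibres are connected, because $X$ is
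complete and connected and $H^2$ is simply connected. They form a polar foliation with sections
$\Sigma_J$.

\pf{No group $N_\Psi\ne\{e\}$ preserves all the fibres.} The Lie algebra of such a group contains the
root space of the highest root. This root space consists of the maps $A_c=c\,\Omega(a,\cdot)a$, with
$c\in\C$, for some fixed $a\ne0$. Suppose that all $A_c$ are everywhere tangent to the fibres. We
apply (8.1) at all points $J'\in\Sigma_J$. For $0\ne e\in P_J$ the vectors $J'e$ span $P_J$, so
$\omega(A_ce,e)=0$. This means that ${\rm Re}\,(c\,\Omega(a,e)^2)=0$ for all $c$. Thus
$$\Omega(a,P_J)=0\qquad\text{for all }J\in X.$$

Since $\Lambda\cap i\Lambda=0$, we have $\Lambda^\perp+i\Lambda^\perp=V$. As
$\dim\Lambda^\perp=2n+1$, the space $\Lambda^\perp$ contains a complex line $\C b$. The vectors
$e_1\in\Lambda^\perp$ with $\Omega(e_1,b)\ne0$ form a non-empty open subset of $\Lambda^\perp$. For
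each of them there is $e_2\in\C b$ with $\Omega(e_1,e_2)=1$. Extending $e_1,e_2$ to a symplectic
basis, we find $J\in X$ with $Je_1=e_2$, and then $e_1\in P_J$. Hence $\Omega(a,\Lambda^\perp)=0$. So
$a=0$, which is a contradiction.\qed

\section*{References}
{\small\parindent0pt\parskip3pt

[A1] M. M. Alexandrino, Singular Riemannian foliations with sections, Illinois J. Math. {\bf48}
(2004) 1163--1182.

[A2] M. M. Alexandrino, On polar foliations and the fundamental group, Results Math. {\bf60} (2011)
213--223.

[BDT] J. Berndt, J. C. D\'iaz-Ramos and H. Tamaru, Hyperpolar homogeneous foliations on symmetric
spaces of noncompact type, J. Differential Geom. {\bf86} (2010) 191--235.

[BT] J. Berndt and H. Tamaru, Cohomogeneity one actions on symmetric spaces of noncompact type,
J. reine angew. Math. {\bf683} (2013) 129--159.

[BoT] A. Borel and J. Tits, \'El\'ements unipotents et sous-groupes paraboliques de groupes
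r\'eductifs I, Invent. Math. {\bf12} (1971) 95--104.

[CLY] J. Chen, X. Liu and W. Yang, Isoparametric submanifolds in products of space forms,
arXiv:2609.37739.

[DL1] J. C. D\'iaz-Ramos and J. M. Lorenzo-Naveiro, Codimension two polar homogeneous foliations on
symmetric spaces of noncompact type, Adv. Math. {\bf472} (2025) 110295.

[DL2] J. C. D\'iaz-Ramos and J. M. Lorenzo-Naveiro, Polar homogeneous foliations on symmetric spaces
of rank one, arXiv:2606.27912.

[DV] M. Dom\'inguez-V\'azquez, Canonical extension of submanifolds and foliations in noncompact
symmetric spaces, Int. Math. Res. Not. (2015) 12114--12125.

[HLO] E. Heintze, X. Liu and C. Olmos, Isoparametric submanifolds and a Chevalley-type restriction
theorem, in: Integrable systems, geometry, and topology, AMS/IP Stud. Adv. Math. {\bf36}, 2006,
151--190.

[Koi] N. Koike, A Cartan type identity for isoparametric hypersurfaces in symmetric spaces,
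arXiv:1010.1652.

[Kol] A. Kollross, Duality of symmetric spaces and polar actions, J. Lie Theory {\bf21} (2011)
961--986.

[KL] A. Kollross and A. Lytchak, Polar actions on symmetric spaces of higher rank, Bull. London
Math. Soc. {\bf45} (2013) 341--350.

[LR] X. Liu and M. Radeschi, Polar foliations on symmetric spaces and mean curvature flow, J. reine
angew. Math. {\bf791} (2022) 135--155.

[L] A. Lytchak, Polar foliations of symmetric spaces, Geom. Funct. Anal. {\bf24} (2014) 1298--1315.

[Wi] S. Wiesendorf, Hyperpolarity of polar foliations of codimension two, arXiv:2611.08480.

[Wu] B. Wu, Isoparametric submanifolds of hyperbolic spaces, Trans. Amer. Math. Soc. {\bf331} (1992)
609--626.
}
\end{document}
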